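# Gradient descent is optimal for Polyak–Łojasiewicz functions already in dimension eight

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gradient descent minimizes a smooth Polyak–Łojasiewicz (PL) function with $O(\kappa\log(\Delta/\varepsilon))$ queries. The known matching lower bounds need a dimension that grows with $\kappa$ and $1/\varepsilon$. We prove the matching bound in dimension 8, for all randomized algorithms and all local oracles, and in dimension 14 for quantum algorithms. The classical lower bound for finding stationary points follows in the same dimensions. The randomized bound fails in dimension 3, where we give an algorithm with $O(\kappa^{3/4}\log(\Delta/\varepsilon))$ queries.

## 1. Introduction

Let $\mathcal P_d(L,\mu,\Delta)$ be the class of functions $f:\mathbb R^d\to\mathbb R$ with $L$-Lipschitz gradient such that
$$|\nabla f(x)|^2\ge 2\mu\,(f(x)-f^*)\ \text{ for all }x,\qquad f(0)-f^*\le\Delta,$$
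where $f^*=\inf f$. Put $\kappa=L/\mu$. An algorithm *solves* this class to accuracy $\varepsilon$ if, for every $f$ in it, the output $x$ satisfies $f(x)-f^*\le\varepsilon$ with probability at least $2/3$.

An oracle is *local* if its answer at $x$ is the same for any two functions that agree near $x$. It may return the value, the gradient, or the whole germ of $f$ at $x$. A randomized $q$-query algorithm is a mixture of deterministic algorithms that make at most $q$ adaptive queries.

A quantum $q$-query algorithm works in $\ell^2(X)\otimes\mathcal K$, for a countable set $X\subset\mathbb R^d$ and a workspace $\mathcal K$ of its choice. It alternates unitaries independent of $f$ with $q$ queries $\sum_x|x\rangle\langle x|\otimes U_x(f)$, and then measures the first register. The unitary $U_x(f)$ may depend arbitrarily on the germ of $f$ at $x$, and may change from query to query.

### Previous results

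Gradient descent uses $O(\kappa\log(\Delta/\varepsilon))$ queries in every dimension [11]. The lower bounds are as follows.

| Source | Algorithms | Dimension | Bound |
|---|---|---|---|
| Yue, Fang, Lin [13] | deterministic, first-order | at least of order $\kappa\log(\Delta/\varepsilon)$ | $\kappa\log(\Delta/\varepsilon)$ |
| Ou, Wang [10] | randomized, gradient only | threshold $\tilde O(\kappa^2\Delta/\varepsilon)$ | $\kappa\log(\Delta/\varepsilon)$ |
| Ou, Wang [10] | randomized, gradient only | fixed | $\log(\Delta/\varepsilon)$ |
| **This paper** | randomized, any local oracle | **8** | $\kappa\log(\Delta/\varepsilon)$ |
| **This paper** | quantum, any local oracle | **14** | $\kappa\log(\Delta/\varepsilon)$ |

Ou and Wang leave the dependence on $\kappa$ open in every fixed dimension $d\ge2$. For $d\ge3$ their noiseless upper bounds do not improve on gradient descent.

A closely related problem is to find $x$ with $|\nabla f(x)|\le\eta$ for a general smooth function. The bound $\Omega(L\Delta/\eta^2)$ is known in dimension polynomial in $1/\eta$, for randomized [5] and quantum [14] algorithms. In fixed dimension it is known for deterministic algorithms that cannot see function values [6]. With function values, the best fixed-dimensional lower bound I know of has order $1/\eta$, which is tight for $d=2$ [7]. See [16] for a recent summary.

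### New results

**Theorem 1.** There is an absolute constant $c_*>0$ with the following property. Let $\kappa\ge2$ and $0<\varepsilon\le\Delta/2$. Solving $\mathcal P_d(L,\mu,\Delta)$ to accuracy $\varepsilon$ with any local oracle takes at least
$$c_*\,\kappa\log(\Delta/\varepsilon)$$
queries, for randomized algorithms if $d\ge8$, and for quantum algorithms if $d\ge14$.

**Corollary 2.** Let $\eta^2\le L\Delta/2$. In the same dimensions and models, finding a point with $|\nabla f|\le\eta$ for $L$-smooth functions with $f(0)-f^*\le\Delta$ takes $\Omega(L\Delta/\eta^2)$ queries.

Indeed, if $\mu=\eta^2/\Delta$, such a point is $\Delta/2$-optimal for every $f\in\mathcal P_d(L,\mu,\Delta)$.

**Theorem 3.** For each fixed $d$, and $\kappa,\varepsilon$ as above, a randomized algorithm solves $\mathcal P_d(L,\mu,\Delta)$ with $O_d(\kappa^{d/4}\log(\Delta/\varepsilon))$ value and gradient queries.

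The new case of Theorem 3 is $d=3$. Thus the least dimension in which gradient descent is optimal among randomized algorithms lies between 4 and 8. We do not determine it exactly. The constant $c_*$ is very small and has not been optimized.

### Idea of the construction

Low-dimensional lower bounds hide a descending trench in a landscape that slopes the other way [12, 4, 7]. Smoothness forces a trench of depth $h$ to have width $\sqrt h$, so a deep trench can be followed in long strides.

We surround the trench by nested *rooms*, which are wide regions whose floors lie only a little above it. Inside a room the trench is shallow, hence narrow. A room is easy to cross, but its small exit and the next room are both hard to find. Room sizes grow doubly exponentially, so the total loss over all scales is a constant factor.

We borrow the clock coordinate from local search [1, 15], geometric shrinking from [13], and smoothing from Lasry and Lions [8]. The quantum argument is a form of the adversary method [3].

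## 2. From a tail bound to a query bound

Let $\xi=(\xi_1,\dots,\xi_T)$ be independent random variables with finite ranges. Let $f_0,\dots,f_T=f$ be random functions, with $f_i$ determined by $\xi_1,\dots,\xi_i$. We call this a *$(T,A,p)$-chain* for accuracy $\varepsilon$ if each point $x$ has a level $\ell(x)\in\{0,\dots,T\}$, depending on $\xi$, such that:

- **(C1)** If $\ell(x)\le i$, then $f_i=f$ near $x$.
- **(C2)** $\Pr[\ell(x)\ge i+u\mid \xi_1,\dots,\xi_i]\le Au^{-p}$ for all $x$, all $i$ and all integers $u\ge1$.
- **(C3)** If $f(x)-f^*\le\varepsilon$, then $\ell(x)=T$.

**Lemma 4.** If $p>1$, there is $\delta=\delta(A,p)>0$ such that every randomized $q$-query algorithm with $q+1\le\delta T$ succeeds on the chain with probability at most $1/4$.

*Proof.* Fix the algorithm's randomness and count its output as a last query. Extend the algorithm arbitrarily to answers on which it is undefined. By (C2),
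$$\mathbb E[(\ell(x)-i)_+\mid\xi_1,\dots,\xi_i]\le A':=A\sum_{u\ge1}u^{-p}.$$
Put $b=\lceil8A'\rceil$ and $J=2(q+1)$, and assume $2Jb\le T$.

We define a list $x_0,\dots,x_{J-1}$. Run the algorithm on $f_{jb}$, and let $x_j$ be its first query not among $x_0,\dots,x_{j-1}$. If there is none, put $x_j=x_0$. The point $x_j$ is determined by $\xi_1,\dots,\xi_{jb}$. Hence
$$Z=\sum_j(\ell(x_j)-jb)_+$$
has mean at most $JA'$. With probability at least $3/4$ we have $Z<Jb/2$. Assume this event.

Call $j$ *good* if $\ell(x_k)\le jb$ for all $k<j$. Each $k$ spoils at most $(\ell(x_k)-kb)_+/b$ values of $j$. So at least $J/2=q+1$ values are good.

If $j$ is good, then $f_{jb}$ and $f$ agree near $x_0,\dots,x_{j-1}$ by (C1). Therefore $x_j$ is the first query of the true run on $f$ that is missing from $x_0,\dots,x_{j-1}$, if there is one. It follows that the list contains the whole true run, including its output. But $\ell(x_j)\le jb+Z<T$ for every $j$, so the output fails by (C3). ∎

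**Lemma 5.** If $p>2$, the same conclusion holds for quantum algorithms.

*Proof.* View the state as a function of $\xi$, that is, as a unit vector $\psi\in L^2(\xi;\ell^2(X)\otimes\mathcal K)$. Let $Q_i$ be conditional expectation given $\xi_1,\dots,\xi_i$, with $Q_{-1}=0$. Put
$$\Pi_i=Q_i-Q_{i-1},\qquad \Pi_I=\sum_{i\in I}\Pi_i,\qquad \Gamma=\sum_{i=0}^T i\,\Pi_i ,$$
where $\Pi_i=0$ for $i>T$. Let $Y_l$ be the projection onto the pairs $(\xi,x)$ with $\ell(x)\ge l$. By (C2), $\|Y_{i+u}Q_i\|\le\sqrt A\,u^{-p/2}$.

Let $O$ be a query to $f$, and let $O'$ be the same query to $f_{i+u-1}$. Then $O'$ commutes with $Q_{i+u-1}$, and $O-O'=(O-O')Y_{i+u}$ by (C1). Hence
$$\|(1-Q_{i+u-1})OQ_i\|\le2\sqrt A\,u^{-p/2}.$$
The same holds for $O^*$. So $\|\Pi_IO\Pi_J\|\le2\sqrt A\,u^{-p/2}$ whenever the intervals $I,J$ are at distance at least $u$.

We now bound $[\Gamma,O]=\sum_{i,j}(i-j)\Pi_iO\Pi_j$. The terms with $|i-j|\le1$ contribute norm at most 2. Every other pair $(i,j)$ lies in a unique product $I\times J$ of dyadic intervals of a common length $2^k$ that are neither equal nor adjacent, but have adjacent parents. Here $J$ is $I$ shifted by $\pm2\cdot2^k$ or $\pm3\cdot2^k$. Subtracting a scalar from $\Gamma$ shows that
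$$\|\Pi_I[\Gamma,O]\Pi_J\|\le8\cdot2^k\|\Pi_IO\Pi_J\|\le16\sqrt A\,2^{k(1-p/2)}.$$
For fixed $k$ and a fixed shift, these blocks have orthogonal domains and orthogonal ranges. Therefore
$$\|[\Gamma,O]\|\le C_1:=2+64\sqrt A\sum_{k\ge0}2^{k(1-p/2)}<\infty .$$

The quantity $\langle\psi,\Gamma\psi\rangle$ starts at 0. Unitaries independent of $f$ preserve it, and each query changes it by at most $C_1$. For $i=\lfloor T/2\rfloor$, the final state thus satisfies $\|(1-Q_i)\psi\|^2\le2C_1q/T$. By (C3), the square root of the success probability is at most
$$\|Y_T\psi\|\le\sqrt A\,(T/2)^{-p/2}+\sqrt{2C_1q/T}.$$
This is at most $1/2$ if $q+1\le\delta T$ and $\delta$ is small. ∎

## 3. Smooth envelopes

A *site* is a pair $(a,h)$, with position $a\in\mathbb R^d$ and weight $h\ge0$. For a nonempty closed set $S$ of sites, define
$$G_S(z)=\min_{(a,h)\in S}\big(h+|z-a|^2\big),\qquad F_S(x)=\max_z\big(G_S(z)-2|z-x|^2\big).$$
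A site is *active at $z$* if it attains the minimum. We omit the subscript $S$ when it is clear.

**Lemma 6.**

1. The maximizer $z=z(x)$ is unique and is 2-Lipschitz in $x$. It is characterized by $x=(z+\bar a)/2$ for some convex combination $\bar a$ of positions active at $z$.
2. $\nabla F(x)=4(z-x)=2(z-\bar a)$. In particular, $\nabla F$ is 12-Lipschitz.
3. $G(x)\le F(x)\le G(z)$ and $|x-z|\le\frac12\sqrt{G(z)}$. If $(a,0)\in S$, then $F(a)=0$.
4. If a closed set $S'\subset S$ contains all sites active at $z(x)$, then $F_{S'}(x)=F_S(x)$.

*Proof.* The function
$$\Psi(z)=2|z|^2-G(z)=|z|^2+\max_{(a,h)\in S}(2a\cdot z-|a|^2-h)$$
is finite and 2-strongly convex. Locally in $z$, the maximum can be restricted to a compact set of sites. By Danskin's formula, $\partial\Psi(z)$ consists of the vectors $2z+2\bar a$.

Now $F(x)=\Psi^*(4x)-2|x|^2$, where $\Psi^*$ is the convex conjugate. The maximizer is characterized by $4x\in\partial\Psi(z)$. It equals $\nabla\Psi^*(4x)$, and $\nabla\Psi^*$ is $\frac12$-Lipschitz. This proves parts 1 and 2.

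The inequalities in part 3 follow from the definitions and from $|z-\bar a|\le\sqrt{G(z)}$. If $(a,0)\in S$, part 1 gives $z(a)=a$, so $F(a)=0$. For part 4, the same $z$ satisfies the characterization for $S'$, and $G_{S'}(z)=G_S(z)$. ∎

We say that $x$ *sees* a site if that site is active at $z(x)$.

## 4. The construction

Let $m\in\{7,13\}$, $d=m+1$ and $\sigma=0.157$. Then $7\sigma>1$ and $13\sigma>2$. The first coordinate of $\mathbb R\times\mathbb R^m$ is called *time*, and its unit vector is $\mathbf e$. The other coordinates are called *lateral*.

Fix a large absolute constant $n_0$, and let $\alpha>0$ be sufficiently small in terms of $n_0$. Let $E\ge\log2$. Eventually $\alpha$ will have order $1/\kappa$, and $E=\log(\Delta/\varepsilon)$. The letter $C$ denotes absolute constants.

### 4.1 Blocks

Put $t_k=-(1-\alpha)^k$ for $k\ge0$. The interval $[t_k,t_{k+1}]$ is a *tick*, and has length $\alpha|t_k|$. Define
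$$K=\Big\lfloor \frac{E}{7\alpha}\Big\rfloor,\qquad N=\min\Big\{K,\Big\lfloor\frac{\log(1/\alpha)}{4000\,\alpha}\Big\rfloor\Big\},\qquad H=\Big\lceil\frac{2\log(1/\alpha)}{\alpha}\Big\rceil .$$
For small $\alpha$ we have $n_0\le1/(20\alpha)\le N<H\le\alpha^{-2}$ and $(1-\alpha)^H\le\alpha^2$. We also have $2\alpha N\le0.001\log N$. Since $(\log n)/n$ decreases for $n\ge3$, it follows that
$$(1-\alpha)^n\ge n^{-0.001}\qquad(3\le n\le N).\tag{1}$$

A *block* of size $n$, where $n_0\le n\le N$, is an interval of $n$ consecutive ticks. Put
$$n'=\lfloor n^{0.8}\rfloor,\qquad P=\lceil n^{0.79}\rceil,\qquad k=\Big\lfloor\frac{n-4P}{n'+P}\Big\rfloor .$$
Divide the block as follows:

> initial pause, move, slot, move, slot, …, slot, move, final pause.

There are $k$ slots of $n'$ ticks each and $k+1$ moves of $P$ ticks each. The final pause has $2P$ ticks. The initial pause takes the remaining ticks, of which there are at least $P$. If $n'\ge n_0$, every slot is itself a block, called a *child*, and is divided recursively. Otherwise the slots are not divided.

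The *roots* are the blocks $[t_{jH},t_{jH+N}]$ with $j\ge0$ and $jH+N\le K$. From now on, "block" means a root or a descendant of a root. This time structure is deterministic.

For a block $B$ of size $n$ starting at time $s$, put
$$\lambda=\alpha|s|,\qquad \rho=\lambda n^{0.785},\qquad W=13\lambda\sqrt n .$$
We add the subscript $B$ when needed. By (1), each tick of $B$ has length between $\lambda n^{-0.001}$ and $\lambda$. For large $n_0$ this gives:
$$\text{any $P$ ticks of $B$ last at least }\lambda n^{0.789}\ge10\rho;\tag{2}$$
$$2\lambda\le W\le\rho n^{-\sigma}\le\rho/10.\tag{3}$$
For a child $D$ of $B$ it also gives
$$\rho_D\le\rho_Bn_B^{-\sigma},\qquad \frac{W_B}{\rho_D}\le13\,n_B^{0.501}n_D^{-0.785}\le n_D^{-\sigma}.\tag{4}$$
Here we used $0.8\cdot0.785=0.785-\sigma$ and $0.501\cdot1.25-0.785<-\sigma$.

Number all the moves of all blocks $1,\dots,T$ in time order.

**Lemma 7.** $T=\Omega(E/\alpha)$, with an absolute implied constant.

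*Proof.* Let $M(n)$ count the moves inside a block of size $n$, including those of its descendants. Set $M(n)=0$ for $n<n_0$. Then $M(n)+1\ge k(M(n')+1)$ and $kn'\ge n(1-Cn^{-0.01})$, with $C$ independent of $n_0$. Sizes at least halve from parent to child. So for large $n_0$, the product of the factors $1-Cn^{-0.01}$ over all generations is at least $1/2$. Hence $M(N)+1\ge N/(2n_0)$.

The number of roots is at least $\max\{1,K/H-1\}\ge K/(2H)$. Either $N=K$ or $N=\Omega(H)$. In both cases $T=\Omega(K)$. ∎

### 4.2 The random path

We define a continuous path $\gamma:\mathbb R\to\mathbb R^m$. It is zero on $(-\infty,-1]$ and changes only during moves. The *centre* of a block $B$ is $c_B=\gamma(s_B)$.

Suppose move $i$ is one of the $k+1$ moves of $B$. Choose $\xi_i$ independently and uniformly from
$$\{\xi\in\mathbb Z^m:|\xi|\le n_B^{0.785}/6\}.$$
During this move, $\gamma$ goes affinely from its current value to the *target* $c_B+\lambda_B\xi_i$. Given $c_B$, counting lattice points shows that
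$$\Pr[\text{the target lies in a given ball of radius }r]\le C(r/\rho_B)^m\qquad(r\ge\lambda_B).\tag{5}$$

### 4.3 Rooms and the function

For a root, put $e=|s|$. For any other block, let $e$ be the time $P$ ticks before its end. The *room* of a block is the convex set
$$R_B=\{(t,w):\ |w-c|\le t-s,\quad |w-c|\le\rho,\quad t\le e\}.$$
The set $S$ consists of two kinds of sites.

- *Path sites* have position $(t,\gamma(t))$, for $t\le0$, and weight 0.
- *Room sites* of $B$ have position $(t,w)\in R_B$ and weight $\Lambda^2+2\Lambda(t-s)$, where $\Lambda=2\lambda_B$.

The hard function is
$$f(\tau,y)=\alpha\tau^2+F_S(\tau,y).$$
By Lemma 6, $f$ is 13-smooth and nonnegative, $f(0,\gamma(0))=0$, and $f(-1,0)=\alpha$.

We record three geometric facts.

**(G1)** *During $B$, the path stays within $\rho_B/3$ of $c_B$. The rooms of the proper descendants of $B$ are laterally within the same distance.* By induction, everything belonging to a child $D$ is laterally within $\rho_D\le\rho_B/10$ of $c_D$. The point $c_D$ is a target of $B$, so it is within $\rho_B/6$ of $c_B$. Moves stay in the ball by convexity.

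**(G2)** *$\gamma$ is $\frac18$-Lipschitz.* A move covers distance at most $2\rho/3$ in time at least $10\rho$.

**(G3)** *After the last move of a root $B$, the path and the rooms of all later blocks are laterally within $2\lambda_B$ of the last target of $B$.* The next root has radius at most $\alpha^2\rho_B\le\lambda_B$. The radii of further roots decrease geometrically, with ratio at most $\alpha^2$.

We say that $B$ *shields* the following sites:

- the path sites from the start of its first move to the end of its last move;
- the room sites of its proper descendants;
- if $B$ is a root, all later path sites and the room sites of all later blocks.

**Lemma 8 (shielding).** Suppose $B$ shields a site at position $a$, and this site is active at $z$. Then $|z-a|<W_B$ and $G(z)<W_B^2$. If $x$ sees the site, then $|x-a|\le2W_B$.

*Proof.* All weights in $R_B$ are less than $W^2=169\lambda^2n$. For a non-root, this follows from $t-s\le n\lambda$. For a root, $t-s\le2\lambda/\alpha\le40n\lambda$, so the weight is at most $164\lambda^2n$.

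By (G1), (G3) and (3), $a$ is laterally within $\rho/3$ of $c$. Its time lies in $[s+10\rho,\,e-5\rho]$. For a non-root this follows from (2). For a root, the upper bound holds because shielded sites have time at most $\alpha^2|s|$, and $10\rho\le|s|$. Hence the closed ball of radius $W$ around $a$ lies in $R_B$.

Suppose $|z-a|\ge W$. Take the room site of $B$ at distance $W$ from $a$ in the direction of $z$. It gives
$$G(z)<W^2+(|z-a|-W)^2\le|z-a|^2\le G(z),$$
a contradiction. So $|z-a|<W$. Then $z\in R_B$, and therefore $G(z)<W^2$. The last claim follows from Lemma 6(3). ∎

## 5. The PL inequality

**Proposition 9.** For every $\xi$, the function $f$ satisfies the PL inequality with $\mu=\alpha/6400$.

*Proof.* Fix $z=(\tau,y)$ and put $g=\alpha\tau^2+G(z)$. Write $y-\gamma(\tau)=rv$ with $r\ge0$ and $|v|=1$. For a site at $a=(t,w)$ that is active at $z$, put
$$D_a=\alpha\tau\mathbf e+z-a.$$
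We will find one vector $V$, with $|V|\le5/4$, such that
$$V\cdot D_a\ge\sqrt{\alpha g}/32\quad\text{for every site active at }z.\tag{6}$$

If $\tau\le0$, then $(\tau,\gamma(\tau))$ is a path site, so $G(z)\le r^2$. An active path site then has $|\tau-t|\le r$, and by (G2),
$$(\tau-t)^2+(r-|\tau-t|/8)^2\le r^2.$$
Consequently,
$$|\tau-t|\le r/4\qquad\text{for active path sites when }\tau\le0.\tag{7}$$

**Case 1: $\tau\le0$ and $r\le\alpha|\tau|$.** No room site is active. Otherwise $G(z)\le r^2$ would give $0<\Lambda\le r$ and $|z-a|\le r$, and hence
$$\alpha|\tau|\le\alpha|s|+\alpha r\le r/2+\alpha r<r.$$
Take $V=-\mathbf e$. By (7), $V\cdot D_a\ge\frac34\alpha|\tau|$. Since $\alpha g\le2\alpha^2\tau^2$, (6) holds.

**Case 2: all other $z$.** Take $V=(\frac14,v)$. There are three kinds of active site to check.

*Path sites, when $\tau\le0$.* Here $\alpha|\tau|<r$, so $\alpha g\le2r^2$. By (7) and (G2),
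$$V\cdot D_a\ge-\tfrac14\big(r+\tfrac r4\big)+r-\tfrac r{32}\ge\tfrac r2 .$$

*Path sites, when $\tau>0$.* Here $\gamma(\tau)=\gamma(0)$ and $G(z)\le\tau^2+r^2$, so $\alpha g\le(\tau+r)^2$. Also
$$V\cdot D_a\ge\tfrac14(\tau+|t|)+r-\tfrac18|t|\ge\tfrac14(\tau+r).$$

*Room sites of a block $B$.* The position $a$ is not the apex $(s,c)$, because the path site there has smaller weight. Completing the square shows that $a$ is the projection of $z-\Lambda\mathbf e$ onto $R_B$. Hence $z-a=\Lambda\mathbf e+\nu$, with a normal vector
$$\nu=\beta_1(-1,\theta)+\beta_2(0,\theta)+\beta_3(1,0),\qquad \beta_1,\beta_2,\beta_3\ge0.$$
The multipliers correspond, in order, to the three constraints defining $R_B$. Each vanishes unless its constraint is tight. If $\beta_1+\beta_2>0$, then $w\ne c$ and $\theta=(w-c)/|w-c|$.

Suppose $\beta_1+\beta_2>0$. Then
$$y-c=(|w-c|+\beta_1+\beta_2)\theta,\qquad \tau=t+\Lambda-\beta_1+\beta_3.$$
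We claim that $|\gamma(\tau)-c|\le|y-c|/3$.

- If $\tau<s$, then $s-\tau\le\beta_1\le|y-c|$, and (G2) gives the claim.
- If $\tau\ge s$ and $|w-c|<\rho$, then $\beta_2=0$ and $\beta_1>0$. So $t-s=|w-c|<\rho$, and $\beta_3=0$. Thus $\tau\le s+\rho+\Lambda$, which is within the initial pause. Hence $\gamma(\tau)=c$.
- If $\tau\ge s$ and $|w-c|=\rho$, it suffices to show $|\gamma(\tau)-c|\le\rho/3$. For a root, this follows from (G1) and (G3). Otherwise the parent of $B$ shields the site, so Lemma 8 and (4) give $\tau\le e+\rho$. Thus $\tau$ lies in $B$, and (G1) applies.

The claim gives $v\cdot\theta\ge(2/3)/(4/3)=1/2$. So, whether or not $\beta_1+\beta_2>0$,
$$V\cdot\nu\ge(\beta_1+\beta_2+\beta_3)/4\ge|\nu|/8 .$$

Put $U=\Lambda+|\nu|\ge|z-a|$. Since $|t|\le|s|$ and $\alpha|s|=\Lambda/2$, we have $\alpha|\tau|\le\Lambda/2+\alpha U\le U$. Therefore
$$V\cdot D_a\ge\tfrac14\big(\tfrac\Lambda2-\alpha U\big)+\tfrac18|\nu|\ge U/16 .$$
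The weight $h$ of the site satisfies $\alpha h\le(2+\alpha)\Lambda^2$. Hence
$$\alpha g=\alpha^2\tau^2+\alpha h+\alpha|z-a|^2\le4U^2.$$
This completes the proof of (6).

Now let $x$ be arbitrary, and take $z=z(x)$ and $\bar a$ from Lemma 6. Averaging (6) gives $|\alpha\tau\mathbf e+z-\bar a|\ge\sqrt{\alpha g}/40$. This vector differs from $\frac12\nabla f(x)$ by at most $\alpha|x-z|\le\frac\alpha2\sqrt g$. For $\alpha\le1/1600$ we obtain $|\nabla f(x)|\ge\sqrt{\alpha g}/40$. Finally,
$$f(x)\le2\alpha\tau^2+2\alpha|x-z|^2+G(z)\le2g.$$
Thus $|\nabla f(x)|^2\ge\alpha f(x)/3200$. Since $f^*=0$, this is the assertion. ∎

## 6. A query rarely sees far ahead

Cut $(-\infty,0]$ at the starting times of the moves. This gives closed intervals numbered $0,\dots,T$, where interval $i\ge1$ begins with move $i$. Let $S_i$ consist of the path sites in interval $i$ and the room sites of the blocks that start in interval $i$. The set $S_i$ is closed and is determined by $\xi_1,\dots,\xi_i$. Define
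$$f_i=\alpha\tau^2+F_{S_0\cup\dots\cup S_i},\qquad \ell(x)=\max\{i:\ x\text{ sees a site of }S_i\}.$$
Here "sees" always refers to the full set $S$.

**Proposition 10.** This is a $(T,A,\sigma m)$-chain for accuracy $\alpha\exp(-E)$, where $A$ is an absolute constant.

*Proof of (C1).* The maps $z(\cdot)$ and $G_{S_i}$ are continuous. So $\ell(x')\le\ell(x)$ for all $x'$ near $x$. Now apply Lemma 6(4).

*Proof of (C3).* Every site of $S_0\cup\dots\cup S_{T-1}$, with time $t$ and weight $h$, satisfies $h+\alpha t^2\ge\alpha t_K^2$. For path sites this holds because $t\le t_K$. For room sites it follows from
$$h\ge4\alpha|s|(t-s),\qquad t^2\ge s^2-2|s|(t-s),\qquad s\le t_K.$$
Also $\alpha\tau^2+(\tau-t)^2\ge(1-\alpha)\alpha t^2$ for all $\tau$. If $\ell(x)<T$, then (C1) and the bound $F\ge G$ give
$$f(x)=f_{T-1}(x)\ge\alpha(1-\alpha)^{2K+1}\ge\alpha\exp(-6\alpha K)>\alpha\exp(-E).$$

*Proof of (C2).* Fix $x=(\tau,y)$ and condition on $\xi_1,\dots,\xi_i$. We may assume $u\ge2$ and $i+u\le T$.

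Let $B_1\subset\dots\subset B_J$ be the blocks whose time intervals contain move $i+1$. Thus $B_J$ is a root. Write $n_j,\rho_j,W_j$ for their parameters. The conditioning fixes all their centres. Hence the targets of their own moves numbered $i+1$ or higher are independent, and each satisfies (5).

Every site of $S_l$ with $l\ge i+2$ is either a path site later than move $i+1$, or a room site of a block that starts after that move. It therefore has one of three types.

- **Type I$_j$, for $j\le J$.** It belongs to a *stage* of $B_j$. A stage is a slot of $B_j$ later than move $i+1$, together with the move following that slot. Its sites are the path sites in this time interval and the room sites of all blocks inside the slot, including the slot itself if it is a block.
- **Type II$_j$, for $j<J$.** It is a path site in the final pause of $B_j$ or in the following move of $B_{j+1}$.
- **Type III.** It is a path site after the last move of $B_J$, or a room site of a block starting after that move.

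A block of size $n_j$ contains at most $n_j$ moves. So sites of types I$_j$ and II$_j$ lie only in sets $S_l$ with $l\le i+2n_j$.

For a deterministic closed time interval $I$, let $\tau_I$ be its point nearest to $\tau$. Suppose $x$ sees a site at $(t,w)$ that is shielded by $B$, with $t\in I$. Lemma 8 and (G2) give
$$\operatorname{dist}(\tau,I)\le2W_B,\qquad |y-\gamma(\tau_I)|\le3W_B+|w-\gamma(t)|.\tag{8}$$

**Type I$_j$.** These sites are shielded by $B_j$. By (2), (3) and (8), only two stages can matter, and they are determined by $\tau$. Let $I$ be one of them. Let $o$ and $o'$ be the targets of the moves just before and just after its slot.

Everything in the slot is laterally within $\rho_jn_j^{-\sigma}$ of $o$, by (G1) and (4). Hence $|w-\gamma(t)|\le2\rho_jn_j^{-\sigma}$ for every site of the stage. Moreover, $\gamma(\tau_I)$ is within $\rho_jn_j^{-\sigma}$ of $(1-\vartheta)o+\vartheta o'$, for a deterministic $\vartheta\in[0,1]$. By (8) and (3), seeing a site of this stage forces
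$$|y-(1-\vartheta)o-\vartheta o'|\le6\rho_jn_j^{-\sigma}.$$
One of the two coefficients is at least $1/2$. Condition on the other target and apply (5). The probability is at most $Cn_j^{-\sigma m}$.

**Type II$_j$.** These sites are shielded by $B_{j+1}$. Let $I$ be their time interval. Then $\gamma(\tau_I)$ is a deterministic convex combination of the last target of $B_j$ and the next target of $B_{j+1}$. Both of these moves are numbered $i+1$ or higher. By (8), seeing such a site forces $|y-\gamma(\tau_I)|\le3W_{j+1}$. Arguing as before, and using (4), the probability is at most
$$C(W_{j+1}/\rho_j)^m\le Cn_j^{-\sigma m}.$$

**Type III.** List the roots from $B_J$ onward as $B^{(1)}=B_J,B^{(2)},\dots$, with last targets $o^{(1)},o^{(2)},\dots$. Put $b=\max\{1,\lfloor(u-1)/N\rfloor\}$. Each root contains at most $N$ moves. So a type III site in $S_l$, with $l\ge i+u$, comes after the last move of $B^{(b)}$.

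Such a site is shielded by each of $B^{(1)},\dots,B^{(b)}$. By Lemma 8 and (G3), seeing it forces
$$|y-o^{(k)}|\le3W_{B^{(k)}}\qquad\text{for all }k=1,\dots,b.$$
Given all the variables $\xi_l$ that precede the last move of $B^{(k)}$, the earlier events are determined. By (5), the $k$-th event then has probability at most $CN^{-0.285m}\le N^{-\sigma m}$. So all $b$ events occur with probability at most $N^{-b\sigma m}$. Since $u\le(b+1)N\le2N^b$, this is at most $Cu^{-\sigma m}$.

Adding the three types, and using $n_{j+1}\ge2n_j$, we conclude that
$$\Pr[\ell(x)\ge i+u\mid\xi_1,\dots,\xi_i]\le C\sum_{j:\,2n_j\ge u}n_j^{-\sigma m}+Cu^{-\sigma m}\le Au^{-\sigma m}.\qquad∎$$

## 7. Proof of Theorem 1

Put $E=\log(\Delta/\varepsilon)$. Adding coordinates on which the functions do not depend preserves both the function class and (C1)–(C3). So does rescaling, with the corresponding change of parameters.

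At least one query is necessary. Indeed, take $a$ with $\mu|a|^2/2=\Delta$. The two functions $\frac\mu2|x\pm a|^2$ lie in the class, and their sets of $\varepsilon$-optimal points are disjoint. It therefore suffices to prove $q+1=\Omega(\kappa E)$.

**Large $\kappa$.** Let $\kappa\ge\kappa_0$, where $\kappa_0$ is a large absolute constant. Set $\alpha=83200/\kappa$, and use the function
$$x\longmapsto\frac\Delta\alpha\,f\Big((-1,0)+\sqrt{\tfrac{L\alpha}{13\Delta}}\;x\Big).$$
It is $L$-smooth and has initial gap $\Delta$. By Proposition 9, its PL constant is at least $L\alpha/83200=\mu$. Proposition 10 gives a chain for accuracy $\varepsilon$, and $T=\Omega(\kappa E)$ by Lemma 7. For $d=8$ the exponent is $7\sigma=1.099$, so Lemma 4 applies. For $d=14$ it is $13\sigma=2.041$, so Lemma 5 applies.

**Bounded $\kappa$.** For $2\le\kappa<\kappa_0$ we need only a chain with $T=\Omega(E)$. We use the classical idea of nested intervals in one dimension (compare [9, 10]).

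Fix a smooth function $\chi$, supported in $[-1,1]$, with $\chi(x)=x$ on $[-\frac12,\frac12]$. Choose $0<b\le\frac14$ with $b\|\chi''\|_\infty\le\frac13$. Let $\xi_i$ be independent uniform signs, and put
$$r_i=(b/2)^i,\qquad a_0=0,\qquad a_i=a_{i-1}+\xi_ibr_{i-1},\qquad I_i=[a_i-r_i,a_i+r_i],$$
$$f_i(x)=\frac{x^2}2-\sum_{j\le i}\xi_j\,b\,r_{j-1}^2\,\chi\Big(\frac{x-a_{j-1}}{r_{j-1}}\Big).$$
The two possible intervals $I_i$ are disjoint and lie in the middle half of $I_{i-1}$. At any point, at most one term of the sum has nonzero second derivative. So $\frac23\le f_T''\le\frac43$, and $f_T$ has condition number at most 2. Its minimizer is $a_T$, and $|a_T|\le2/7$. Hence its initial gap is less than $1/13$.

Let $\ell(x)$ be the largest $i\in\{1,\dots,T\}$ with $x\in I_{i-1}$, or 0 if there is none. Then (C1) holds, and the probability in (C2) is at most $2^{1-u}$. Outside $I_{T-1}$ the gap is at least $r_{T-1}^2/12$. So (C3) holds for accuracy $\exp(-E)/13$ if
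$$T=1+\Big\lfloor \frac{E}{2\log(2/b)}\Big\rfloor.$$
Rescale so that the smoothness bound $4/3$ becomes $L$ and the gap bound $1/13$ becomes $\Delta$. Lemmas 4 and 5 finish the proof. ∎

## 8. Proof of Theorem 3

We apply Aldous's sampling idea [2] at successive scales, with a distance penalty of the kind used in trapping algorithms [4, 7].

It suffices to halve a known bound on the gap, with certainty, using $O_d(\kappa^{d/4})$ queries in expectation. We then repeat this $\lceil\log_2(\Delta/\varepsilon)\rceil$ times and truncate the run by Markov's inequality.

Rescale so that $L=1$ and the known gap bound is $2\kappa$. Then $|\nabla f|\ge1$ wherever $f-f^*\ge\kappa/2$. Call a point *good* if its gap is at most $\kappa$. Put
$$s_j=2^{-j}\kappa,\qquad b_j=\frac12-\frac1{j+2}.$$
We give a procedure $\mathrm{Descend}(x,j)$ that either queries a good point or returns $x'$ with
$$f(x')+b_j|x'-x|\le f(x)-s_j.\tag{9}$$
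We run it with $j=0$ from the current point and query the returned point. The best point queried is then good.

If $s_j\le2$, take 16 normalized gradient steps of length $1/2$, stopping if the gradient vanishes. Unless a good point is met, each step lowers $f$ by at least $3/8$ and raises the penalty by at most $1/4$. This gives (9).

Otherwise put $s=s_j$, $R=s/(b_{j+1}-b_j)$ and $\phi(p)=f(p)+b_{j+1}|p-x|$. Take a grid of closed cubes of diameter $\sqrt s/4$, and keep those that meet the ball of radius $R+2s$ around $x$. Their number is $M=O_d(s^{d/2}(j+3)^{2d})$.

For a cube with centre $v$, put $v^+=v-\nabla f(v)$. The *score* of the cube is $\phi(v^+)$, which costs two queries. Let $p$ lie in the cube, and write $r=|p-v|$ and $g=|\nabla f(v)|$. Smoothness gives
$$\phi(v^+)-\phi(p)\le-\frac{g^2}2+\frac g2+gr+\frac{r^2}2+\frac r2\le\Big(r+\frac12\Big)^2\le\frac s4.\tag{10}$$
The same bound holds with $f$ in place of $\phi$.

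The procedure has three steps.

1. Score $\lceil\sqrt M\rceil$ independent uniformly random cubes, and let $a$ be the least score. Let $x_1$ be whichever of $x$ and the corresponding point $v^+$ has smaller $\phi$. Call a cube *low* if its score is less than $a$.
2. Compute $x_2=\mathrm{Descend}(x_1,j+1)$. If $|x_2-x|\ge R$, return $x_2$.
3. Otherwise, score a cube containing $x_2$. Whenever a cube scored in this step is low, score all kept cubes that touch it. Return the point $v^+$ of least score found.

**Correctness.** Suppose no good point is queried. By induction and the triangle inequality,
$$\phi(x_2)\le\phi(x_1)-s/2\le\min\{a,f(x)\}-s/2.$$
If $|x_2-x|\ge R$, then (9) follows from the definition of $R$.

Otherwise, follow the unit-speed gradient descent curve from $x_2$ for length $2s$, or until the gap is at most $\kappa/2$. Along this curve, $\phi$ decreases at rate at least $1/2$. By (10), every cube that the curve meets is low. So step 3 scores all these cubes.

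If the curve reached gap at most $\kappa/2$, then (10) for $f$ would give a queried point of gap at most $\kappa/2+s/4\le\kappa$. This is excluded. Hence the curve has full length, and some score is at most $\phi(x_2)-s+s/4\le f(x)-s$. This proves (9).

**Cost.** One additional random cube would score strictly below all the sampled cubes with probability at most $1/(\lceil\sqrt M\rceil+1)$. So the expected number of low cubes is at most $\sqrt M$. Steps 1 and 3 therefore cost $O_d(\sqrt M)$ queries in expectation. There is one recursive call per level, so the total expected cost is
$$\sum_{j\ge0}O_d\big((2^{-j}\kappa)^{d/4}(j+3)^d\big)=O_d(\kappa^{d/4}).\qquad∎$$
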